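\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,float,hyperref}
\usepackage[a4paper,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{Exceptional times for the connectivity of the uniform spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The interlacement Aldous--Broder algorithm turns the uniform spanning forest of $\Z^d$, $d\ge3$, into a stationary process. At a fixed time the forest is connected if and only if $d\le4$. Hutchcroft asked whether this dichotomy fails at exceptional times. We answer the question in every dimension. For $d=3$ and $d=4$, the forest is disconnected on a set of times of Hausdorff dimension $1-\alpha$ and $1$ respectively, where $\alpha$ is the intersection exponent of three-dimensional loop-erased random walk. For $d=5$ and $d=6$, it is connected on a dense set of times of Hausdorff dimension $1/2$ and $0$ respectively. For $d\ge7$, it has infinitely many components at all times.
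\end{abstract}

\section{Introduction}
The \emph{uniform spanning forest} (USF) of $\Z^d$ is the weak limit of uniformly chosen spanning trees of large boxes. Pemantle \cite{Pem91} constructed it and proved that it is a single tree for $d\le4$ and has infinitely many components for $d\ge5$. Wilson's algorithm \cite{Wil96,BLPS01} builds it from loop-erased random walks (LERW), so that connectivity becomes a question about intersections of paths.

In three dimensions the relevant quantity is the exponent $\alpha$ governing the probability that a LERW and an independent simple random walk avoid each other. The work of Lawler \cite{Law99} and Shiraishi \cite{Shi18} gives its existence and the bounds $1/3\le\alpha<1$, and Li and Shiraishi \cite{LS19} obtained estimates that are sharp up to constants. Recently Li, Liu and Shiraishi \cite{LLS26} expressed the tail exponents of the past of a vertex in terms of $\alpha$. Their main device is to run Wilson's algorithm from a sparse mesh, which upgrades an estimate for one given vertex to an estimate for all vertices of a region at once.

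This paper concerns a dynamical version of the forest. Hutchcroft \cite{Hut18} extended the algorithm of Aldous \cite{Ald90} and Broder \cite{Bro89} to transient graphs, replacing the random walk by Sznitman's random interlacements \cite{Szn10}. The result is a stationary process $(\F_t)_{t\in\R}$ in which each $\F_t$ is a USF. This process has become a basic tool in high dimensions \cite{Hut20} and in dimension four \cite{HS23}.

A property that holds almost surely at each fixed time may fail at exceptional times. Such times were studied for percolation by H\"aggstr\"om, Peres and Steif \cite{HPS97}, Schramm and Steif \cite{SS10}, and Garban, Pete and Schramm \cite{GPS10}, and for random walk in \cite{BHPS03}. In the closing section of \cite{Hut18}, Hutchcroft described the times at which a component of $\F_t$ has more than one end, and left open the following questions.
\begin{itemize}
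\item For $d=3,4$, are there times at which $\F_t$ is disconnected?
\item For $d\ge5$, are there times at which $\F_t$ is connected?
\end{itemize}
We are not aware of an earlier answer to either. We settle both and compute the dimension of the exceptional sets.

\medskip

To state the results, put
\[
\mathcal D:=\{t\in\R:\F_t\text{ is disconnected}\},\qquad \mathcal C:=\R\setminus\mathcal D .
\]
The process is defined in Section~\ref{sec:AB}, and $\alpha$ in Proposition~\ref{prop:Es}.

\begin{thm}[Disconnection times]\label{thm:low}
Let $d\in\{3,4\}$. Almost surely, for every interval $J$ of positive length,
\[
\dimH(\mathcal D\cap J)=\begin{cases}1-\alpha,&d=3,\\ 1,&d=4.\end{cases}
\]
In particular $\mathcal D$ is dense.
\end{thm}

\begin{thm}[Connection times]\label{thm:mid}
Let $d\in\{5,6\}$. Almost surely $\mathcal C$ contains a dense $G_\delta$ subset of $\R$, and for every interval $J$ of positive length,
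\[
\dimH(\mathcal C\cap J)=\frac{6-d}{2}.
\]
\end{thm}

\begin{thm}[No connection times]\label{thm:high}
Let $d\ge7$. Almost surely $\F_t$ has infinitely many components for every $t\in\R$.
\end{thm}

\begin{table}[H]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|c|c|c|}
\hline
Dimension & At a fixed time & Exceptional times & Hausdorff dimension\\
\hline
$d=3$ & connected & exist & $1-\alpha\ (\approx0.624)$\\
$d=4$ & connected & exist & $1$\\
$d=5$ & disconnected & exist & $1/2$\\
$d=6$ & disconnected & exist & $0$\\
$d\ge7$ & disconnected & do not exist & --\\
\hline
\end{tabular}
\caption{Exceptional times for connectivity. The numerical value is taken from the simulations in \cite{Wil10} and is not used in the proofs.}
\end{table}

The proof of Theorem~\ref{thm:low} follows the second-moment scheme of dynamical percolation \cite{HPS97,SS10}. Its main input is a bound on the probability that \emph{some} two vertices of a ball of radius $r$ are not joined within distance $R$. We obtain this bound with the mesh method of \cite{LLS26}; earlier mesh arguments for spanning trees appear in \cite{ABNW99,Sch00}. The estimates of \cite{LLS26} lose a factor $R^\varepsilon$, which a second-moment argument cannot afford. We therefore choose the mesh adaptively, and lose only a power of $\log r$. In dimension four we also use the Wilson-algorithm description of the one-point function of the past from \cite{LLS26}. We use the methods of that paper but none of its theorems.

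Theorems~\ref{thm:mid} and \ref{thm:high} rest on the principle, exploited in \cite{Hut18,Hut20}, that a path of the forest is destroyed at a rate equal to its capacity. For $d\ge5$, two given vertices are joined by a path of length about $L$ with probability about $L^{(4-d)/2}$, and such a path survives for a time about $1/L$. One therefore expects $L^{(6-d)/2}$ such connections per unit time. The same threshold decides whether two interlacement trajectories can be linked by a third \cite{PT11,RS12}.

Section~\ref{sec:prelim} fixes notation and recalls the forest and its dynamics. Section~\ref{sec:ball} estimates the probability that a ball is disconnected at a fixed time. Section~\ref{sec:low} proves Theorem~\ref{thm:low}, and Section~\ref{sec:high} proves Theorems~\ref{thm:mid} and \ref{thm:high}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
\noindent\textbf{Constants.} The positive constants $c,C$ depend only on $d$ unless stated otherwise, and may vary between occurrences. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ when also $g\lesssim f$.

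\medskip\noindent\textbf{Sets and connections.} Let $B(x,r):=\{y\in\Z^d:|y-x|<r\}$ and $B_r:=B(0,r)$, with the Euclidean norm. The outer vertex boundary of $B_r$ is $\partial B_r$, and $e_1$ is the first unit vector. In a given forest, $x\lr y$ means that $x$ and $y$ are joined by a path, and $x\lr_R y$ means that they are joined by a path contained in $B_R$.

\medskip\noindent\textbf{Walks.} Under $P_x$, $S$ is a simple random walk from $x$, and $S'$ denotes an independent copy. We write $T_R$ for the exit time of $B_R$ by the walk in question, $G$ for the Green's function, and $G_R$ for the Green's function killed at $T_R$. Chronological loop erasure is denoted by $\LE$.

\subsection{Random walk and loop-erased random walk}
The following facts are in \cite[Chapters 1 and 2]{Law91}. We have $P_x(S_n=y)\lesssim(n+1)^{-d/2}$ and $G(x,y)\asymp(1+|x-y|)^{2-d}$, and $G_{2r}(0,y)\gtrsim r^{2-d}$ for $y\in B_r$. A walk started in $B_{3m/4}$ leaves $B_m$ at any given vertex with probability $O(m^{1-d})$. If $f\ge0$ is harmonic in $B_m$, then
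\begin{equation}\label{eq:grad}
|f(v)-f(0)|\lesssim \frac{|v|}{m}f(0)\qquad(|v|\le m/2).
\end{equation}
For finite $K$, let $e_K(x):=\mathbf 1_K(x)P_x(S[1,\infty)\cap K=\varnothing)$ and $\cp(K):=\sum_xe_K(x)$. Capacity is monotone and subadditive, $\cp(K)\le|K|$, and $\cp(B_R)\asymp R^{d-2}$. Moreover
\begin{equation}\label{eq:cap}
P_x(S\text{ hits }K)=\sum_yG(x,y)e_K(y),\qquad
\cp(K)\ge\frac{|A|^2}{\sum_{u,v\in A}G(u,v)}\quad(\varnothing\ne A\subseteq K).
\end{equation}
The first identity is the last-exit decomposition, which also holds for the walk killed on leaving a ball. Taking one vertex of $A$ in each of $\asymp r$ consecutive parallel hyperplanes gives
\begin{equation}\label{eq:pathcap}
\cp(K)\gtrsim r/\log r\qquad\text{if $K$ is connected with diameter at least }r\ge2 .
\end{equation}

\begin{prop}[{\cite[Corollary 1.3]{LS19}}]\label{prop:Es}
Let $d=3$, and let $S,S'$ start at $0$. Put $\lambda:=\LE(S[0,T_R])$, and let $\lambda^{>m}$ be the part of $\lambda$ from its last visit to $\partial B_m$ onwards. There is $\alpha\in[1/3,1)$ such that, for $1\le m<R$,
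\[
P(\lambda\cap S'[1,T_R]=\varnothing)\asymp R^{-\alpha},\qquad
P(\lambda^{>m}\cap S'[1,T_R]=\varnothing)\asymp(m/R)^{\alpha}.
\]
\end{prop}

In dimension four a crude bound suffices. For walks from $0$, \cite[Chapters 3 and 4]{Law91} gives $P(S[0,n^2]\cap S'[1,n^2]=\varnothing)\gtrsim1/\log n$. The probability that $S'$ visits $S[0,n]$ after time $n^2$ is $O(1/n)$. Hence
\begin{equation}\label{eq:4d}
P\bigl(S[0,n]\cap S'[1,\infty)=\varnothing\bigr)\gtrsim1/\log n\qquad(d=4,\ n\ge2).
\end{equation}

Call $j\in\Z$ a \emph{cut time} of a two-sided path $W$ if $W(-\infty,j]\cap W[j+1,\infty)=\varnothing$. For the two-sided simple random walk in $d\ge5$, the probability $\kappa$ that $0$ is a cut time is positive \cite[Chapter 3]{Law91}. By the ergodic theorem, cut times have density $\kappa$ in both directions.

\begin{lemma}\label{lem:cut}
For $d=5$ and $m\ge2$, the probability that $m$ given consecutive integers contain no cut time of the two-sided walk is $O(m^{-1/2}\log^2m)$.
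\end{lemma}
\begin{proof}
Split the integers into $k=\lceil A\log m\rceil$ blocks of length about $b=m/k$, where $A$ is a large constant. The midpoint of a block is a cut time for the piece of the walk in that block with probability at least $\kappa$, independently over blocks. It has this property without being a cut time with probability at most $\sum_{n\ge b/3}nP_0(S_n=0)\lesssim b^{-1/2}$. The required probability is thus at most $(1-\kappa)^k+Ckb^{-1/2}$.
\end{proof}

\subsection{The USF and Wilson's algorithm}
We refer to \cite{BLPS01,LP16} for this subsection. Wilson's algorithm rooted at infinity generates the wired USF of a transient network. One runs a random walk from a chosen vertex until it hits the forest built so far, or forever if it never does, and adds its loop erasure. Each vertex then has a \emph{parent}, the next vertex on its loop-erased path. Iterating gives the \emph{future} $\Gamma_x$ of $x$, which has the law of $\LE(S[0,\infty))$ under $P_x$.

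Stopping the walks also at $T_R$ gives the \emph{wired forest of $B_R$}, whose law we denote by $\PP^{\mathrm w}_R$. The starting vertices may be chosen adaptively and with extra randomness, since the cycle-popping construction does not depend on their order.

We use the following monotonicity. Restricted to the edges inside a ball, both the USF of $\Z^d$ and the wired forest of any larger ball stochastically dominate the wired forest of that ball.

\subsection{Interlacements and the Aldous--Broder dynamics}\label{sec:AB}
A \emph{trajectory} is a two-sided nearest-neighbour path that visits each vertex finitely often, taken modulo shifts of the index. The interlacement measure $\mu$ on trajectories \cite{Szn10,Tei09} is determined as follows. Restrict to trajectories that visit a finite set $K$, and give the first visit the index $0$. Then, for $x\in K$,
\begin{equation}\label{eq:mu}
\mu\bigl(W_0=x,\ (W_{-n})_{n\ge0}\in\mathcal A,\ (W_n)_{n\ge0}\in\mathcal B\bigr)
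=P_x\bigl(\mathcal A,\ S[1,\infty)\cap K=\varnothing\bigr)P_x(\mathcal B).
\end{equation}
On a general transient network one uses the network walk and multiplies the right side by the total conductance at $x$. Formula \eqref{eq:mu} corresponds to conductances $1/(2d)$.

The trajectories that visit $K$ have mass $\cp(K)$. Those with $W_0=x$ are dominated by the law of the two-sided walk from $x$. By \eqref{eq:cap} and \eqref{eq:mu}, for finite $A,B$,
\begin{equation}\label{eq:both}
\mu(W\text{ meets both }A\text{ and }B)\ge\cp(A)\cp(B)\min_{u\in A,v\in B}G(u,v).
\end{equation}

Let $\I$ be a Poisson process of pairs $(W,s)$ with intensity $\mu(dW)\,ds$, $s\in\R$. We call $s$ the \emph{arrival time} of $W$, and write $\I_J$ for the points with arrival time in $J$. Given $t$ and a vertex $v$, take the earliest trajectory in $\I_{[t,\infty)}$ that visits $v$. The parent of $v$ in $\F_t$ is the vertex from which this trajectory first enters $v$. Passing to the parent decreases the pair (arrival time, index of first visit) lexicographically, so $\F_t$ is a forest for every $t$. We define $\F_{t+}$ in the same way from $\I_{(t,\infty)}$.

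\begin{thm}[{\cite[Theorem 1.1]{Hut18}}]\label{thm:AB}
On a connected, locally finite, transient network, $\F_t$ has for each fixed $t$ the law of the oriented forest produced by Wilson's algorithm rooted at infinity.
\end{thm}

We write $\F$ for a forest with this law on $\Z^d$. For $s<t$, the forest $\F_s$ is obtained from $\F_t$ by overwriting the parents of the vertices visited by $\I_{[s,t)}$. The new parents depend only on $\I_{[s,t)}$, and they are themselves visited by it.

Say that an event $A$ for oriented forests is \emph{witnessed} by a finite set $K=K(\F)$, defined for $\F\in A$, if every forest with the same parents on $K$ also belongs to $A$ and has the same witness. For example, $\{x\nlr_Ry\}$ is witnessed by $B_R$, and $\{x\lr y\}$ by the vertex set of the path from $x$ to $y$.

\begin{lemma}\label{lem:first}
If $A$ is witnessed by $K$, then for $\delta>0$,
\[
\PP\bigl(\F_t\in A\text{ for some }t\in[0,\delta]\bigr)\le\E\bigl[(1+\delta\cp(K(\F)))\mathbf 1_{\{\F\in A\}}\bigr].
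\]
\end{lemma}
\begin{proof}
Suppose $\F_t\in A$ with $t\in[0,\delta]$, and let $(W,s)$ be the last arrival strictly before $t$ that visits $K(\F_t)$. If $s<0$, then $\F_0\in A$. Otherwise $s\in[0,\delta]$, $\F_{s+}\in A$, and $W$ visits $K(\F_{s+})$. By Mecke's formula, the expected number of such arrivals is $\delta\,\E[\cp(K(\F))\mathbf 1_{\{\F\in A\}}]$.
\end{proof}

\begin{lemma}\label{lem:clock}
Let $H(\F)$ be a set of trajectories that depends only on the parents of the vertices in a fixed finite set, with $\mu(H(\F))<\infty$. Let $J$ be a bounded interval, and let $N$ count the $(W,s)\in\I_J$ with $W\in H(\F_{s+})$. Then, for $u>0$,
\[
\PP\Bigl(N=0,\ \int_J\mu(H(\F_s))\,ds\ge u\Bigr)\le e^{-u}.
\]
\end{lemma}
\begin{proof}
When time runs backwards, $H(\F_{s+})$ is predictable. The counting process of these arrivals therefore has intensity $\mu(H(\F_{s+}))$. The indicator that it is still zero, multiplied by the exponential of its compensator, is a martingale with mean one.
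\end{proof}

\section{Estimates for the disconnection of a ball}\label{sec:ball}
In this section $d\in\{3,4\}$ and $R\ge100$. Define
\[
\pi(R):=\PP(0\nlr_Re_1),\qquad \Pi(r,R):=\PP(x\nlr_Ry\text{ for some }x,y\in B_r),
\]
with the convention $\Pi(r,R):=1$ for $r>R$. For the wired forest, put
\[
\phi_R(v):=\PP^{\mathrm w}_R(0\nlr_Rv),\qquad w(R):=\phi_R(e_1).
\]
Let $\lambda$ be the LERW from $0$ stopped on leaving $B_R$, and set
\[
h(v):=P_v\bigl(S[0,T_R)\cap\lambda=\varnothing\mid\lambda\bigr),
\]
which equals $1$ outside $B_R$. Wilson's algorithm gives $\phi_R(v)=\E h(v)$ for $v\in B_R$.

\subsection{Two-point estimates}
\begin{lemma}\label{lem:compare}
We have $w(4R)\lesssim\pi(R)\le w(R)$. Moreover $w(R)\gtrsim R^{-\alpha}$ if $d=3$, and $w(R)\gtrsim1/\log R$ if $d=4$.
\end{lemma}
\begin{proof}
The bound $\pi(R)\le w(R)$ is monotonicity. For the other one, run independent walks $X$ from $0$ and $Y$ from $e_1$. With probability $w(4R)$, the path $Y[0,T_{4R})$ avoids $\LE(X[0,T_{4R}])$. With conditional probability at least $c$, neither walk visits $B_{R+1}$ after leaving $B_{4R}$. In that case the initial segment of $\LE(X[0,T_{4R}])$, up to its first vertex outside $B_R$, is never erased and is never visited by $Y$. Hence $0\nlr_Re_1$ in Wilson's algorithm rooted at infinity.

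By symmetry, $w(R)=P(\lambda\cap S'[1,T_R)=\varnothing)$ with $S'$ started at $0$. The lower bounds now follow from Proposition~\ref{prop:Es}, and from \eqref{eq:4d} with $n=\lceil R^3\rceil$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $2\le r\le R/4$ and $v\in B_r$. Then $\phi_R(v)\lesssim(r/R)^\alpha$ if $d=3$, and $\phi_R(v)\lesssim w(R/2)\log r$ if $d=4$.
\end{lemma}
\begin{proof}
Let $d=3$. Replacing $\lambda$ by $\lambda^{>2r}$ in the definition of $h$ gives a function $h'\ge h$ that is harmonic in $B_{2r}$. By \eqref{eq:grad}, $h(v)\lesssim h'(0)$. Proposition~\ref{prop:Es} gives $\E h'(0)\lesssim(r/R)^\alpha+R^{-2}$, where the last term allows for the two paths having the same exit point.

Let $d=4$. For $z\in B_R$, put
\[
q(z):=\E\bigl[\mathbf 1_{\{z\in\lambda\}}P_z(S[1,T_R)\cap\lambda=\varnothing\mid\lambda)\bigr].
\]
The last-exit decomposition gives $1-\phi_R(v)=\sum_zG_R(v,z)q(z)$. Since $\phi_R(0)=0$,
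\begin{equation}\label{eq:potential}
\sum_zG_R(0,z)q(z)=1,\qquad \phi_R(v)=\sum_z\bigl(G_R(0,z)-G_R(v,z)\bigr)q(z).
\end{equation}
The event $\{z\in\lambda\}$ says that $0$ is in the past of $z$. As in \cite{LLS26}, we start Wilson's algorithm at $z$, obtaining a path $\lambda^z$, and run the second walk from $0$. The event occurs exactly when this walk first hits $\lambda^z$ at $z$. This has conditional probability at most $G(0,z)$, and it implies $\lambda\supseteq\lambda^z$. Hence, for $|z|\le R/2$,
\[
q(z)\le G(0,z)\,\frac1{2d}\sum_{y\sim z}\PP^{\mathrm w}_R(y\nlr_Rz)\le G(0,z)\,w(R/2),
\]
by monotonicity applied to $B(z,R/2)$.

We now split the second sum in \eqref{eq:potential}. The terms with $|z|\le2r$ contribute at most
\[
w(R/2)\sum_{|z|\le2r}G(0,z)^2\lesssim w(R/2)\log r .
\]
For $|z|>2r$, \eqref{eq:grad} gives $|G_R(0,z)-G_R(v,z)|\lesssim r|z|^{-1}G_R(0,z)$. So the terms with $2r<|z|\le R/2$ contribute at most $Cw(R/2)\,r\sum_{|z|>2r}|z|^{-5}\lesssim w(R/2)$. By the first identity in \eqref{eq:potential}, the remaining terms contribute at most $Cr/R$. Finally $r/R\lesssim\log r/\log R\lesssim w(R/2)\log r$ by Lemma~\ref{lem:compare}.
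\end{proof}

\subsection{Mesh estimates}
\begin{prop}\label{prop:mesh}
There is a constant $r_*$ such that, for $r_*\le r\le R/24$,
\[
\Pi(r,R)\lesssim(\log r)^{41}\max_{v\in B_{6r}}\phi_R(v).
\]
\end{prop}
\begin{proof}
By monotonicity we may work under $\PP^{\mathrm w}_R$. Start Wilson's algorithm with $\lambda$, and let $M:=\max_{u\in B_{3r}}h(u)$. The function $h$ is nonnegative and subharmonic in $B_R$. So $M\lesssim m^{1-d}\sum_{v\in\partial B_m}h(v)$ for each integer $m\in[4r,5r]$. Averaging over $m$ gives
\begin{equation}\label{eq:M}
\E M\lesssim\max_{v\in B_{6r}}\phi_R(v).
\end{equation}

From now on we condition on $\lambda$. Let $\mathcal T$ be the set of vertices of $B_R$ sampled so far. Call a subsequent walk \emph{long} if it leaves $B_R$ before hitting $\mathcal T$. If no walk is long, every sampled vertex is joined to $0$ within $B_R$. Since $\mathcal T\supseteq\lambda\cap B_R$, a walk from $B_{3r}$ is long with conditional probability at most $M$.

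Put $\rho:=r/\log^{10}r$. Choose $\Lambda\subseteq B_{2r}$ with $|\Lambda|\lesssim\log^{10d}r$ such that the balls $B(z,\rho)$, $z\in\Lambda$, cover $B_{2r}$. Call $z\in\Lambda$ \emph{settled} if
\[
\cp\bigl(\mathcal T\cap B(z,2\rho)\bigr)\ge\rho^{d-2}/\log^8r .
\]

\smallskip\noindent\emph{Step 1: settling the mesh.}
For each $z\in\Lambda$ in turn, as long as $z$ is not settled, run a walk $X$ from a uniformly chosen vertex of $B(z,\rho)$. We claim that each attempt settles $z$ with conditional probability at least $c/\log r$.

If $d=3$, then after one attempt $\mathcal T$ contains a path in $B(z,2\rho)$ of diameter at least $\rho-1$. By \eqref{eq:pathcap}, $z$ is then settled.

Let $d=4$. Continue $X$ forever, put $n:=\lfloor\rho^2/\log^2\rho\rfloor$, and let
\[
A:=\{X_j:0\le j\le n,\ X[0,j]\cap X[j+1,\infty)=\varnothing\}.
\]
By \eqref{eq:4d} and time reversal, $\E|A|\gtrsim n/\log n$. As $|A|\le n+1$, we have $|A|\ge cn/\log n$ with probability at least $c/\log n$. Each of the following three events has probability $O(\log^{-2}r)$.
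\begin{itemize}
\item The path $X[0,n]$ leaves $B(z,2\rho)$.
\item The sum $\sum_{i,j\le n}G(X_i,X_j)$, whose mean is $O(n\log n)$, exceeds $n\log^3n$.
\item The walk $X$ hits $\mathcal T\cap B(z,2\rho)$. Here we use \eqref{eq:cap}, the assumption that $z$ is not settled, and the fact that $G(\cdot,y)$ has average $O(\rho^{-2})$ over $B(z,\rho)$, uniformly in $y$.
\end{itemize}
Suppose that $|A|\ge cn/\log n$ and that none of the three events occurs. Then $X$ is stopped after time $n$, so $A$ lies on the new branch, and $A\subseteq B(z,2\rho)$. By \eqref{eq:cap}, $\cp(A)\gtrsim n/\log^5n\gtrsim\rho^2/\log^7r$. For large $r$ this settles $z$, which proves the claim.

The expected number of walks in Step 1 is therefore $O(\log^{41}r)$. The probability that one of them is long is $O(M\log^{41}r)$.

\smallskip\noindent\emph{Step 2: the remaining vertices.}
Now every mesh point is settled. Let $x\in B_{2r}$, and take $z\in\Lambda$ with $x\in B(z,\rho)$. Apply the last-exit decomposition in $B(x,6\rho)$ to the set $\mathcal T\cap B(z,2\rho)\subseteq B(x,3\rho)$. It shows that a walk from $x$ hits $\mathcal T$ before leaving $B(x,6\rho)$ with probability at least $c/\log^8r$. A walk from $B_r$ thus reaches $\partial B_{2r}$ without hitting $\mathcal T$ with probability at most
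\[
\bigl(1-c/\log^8r\bigr)^{r/(7\rho)-1}\le e^{-c\log^2r}.
\]
By the strong Markov property, it is long with probability at most $Me^{-c\log^2r}$. Running walks from all vertices of $B_r$ therefore produces a long one with probability $O(M)$. Taking expectations and using \eqref{eq:M} finishes the proof.
\end{proof}

Set $a:=\alpha$ if $d=3$ and $a:=0$ if $d=4$. Call $R\ge\max(100,24r_*)$ \emph{regular} if either $d=3$, or $d=4$ and $w(4R)\ge w(R/2)/2$. Since $w(R)\gtrsim1/\log R$ for $d=4$, there are arbitrarily large regular $R$.

\begin{cor}\label{cor:ball}
For regular $R$ and all $r\ge2$, we have $\Pi(r,R)\lesssim r^a(\log r)^{42}\,\pi(R)$.
\end{cor}
\begin{proof}
For $r_*\le r\le R/24$, combine Proposition~\ref{prop:mesh} with Lemmas~\ref{lem:compare} and \ref{lem:two}. Smaller $r$ are covered by monotonicity in $r$. For $r>R/24$, the right side is bounded below by Lemma~\ref{lem:compare}.
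\end{proof}

\section{Application to dimensions three and four}\label{sec:low}
Let $A_t(R)$ be the event that $0\nlr_Re_1$ in $\F_t$. The next estimate holds whatever the forest at the later time may be.

\begin{prop}\label{prop:twotime}
Let $R$ be regular and $\delta:=t-s\in(0,1]$. Then almost surely
\[
\PP\bigl(A_s(R)\mid\I_{[t,\infty)}\bigr)\lesssim\delta^{-a}\log^{45}(e/\delta)\,\pi(R).
\]
\end{prop}
\begin{proof}
Let $\mathcal V$ be the set of vertices visited by $\I_{[s,t)}$. For $r\le R$, let $E(r)$ be the event that $u\nlr_Rv$ in $\F_s$ for some $u,v\in\mathcal V\cap B_r$. For $r>R$, let $E(r)$ be the sure event. The futures of vertices of $\mathcal V$ stay in $\mathcal V$, so $E(r)$ depends only on $\I_{[s,t)}$. Also $\PP(E(r))\le\Pi(r,R)$.

We first show that, for $r\ge4$ and a fixed set $L\subseteq B_r$,
\begin{equation}\label{eq:doob}
\PP\bigl(E(2r)\mid\mathcal V\cap L=\varnothing\bigr)\lesssim r^{2d}\,\Pi(3r,R).
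\end{equation}
We may assume $3r\le R$. Let $g(x):=P_x(S\text{ never hits }L)$, and give the edges of $\{g>0\}$ the conductances $g(x)g(y)/(2d)$. This network is connected and transient. Its total conductance at $x$ is $g(x)^2$, and its walk is simple random walk conditioned to avoid $L$. By \eqref{eq:mu}, its interlacement measure is the restriction of $\mu$ to trajectories that avoid $L$.

Under the conditioning, $\I_{[s,t)}$ is thus an interlacement process of this network. Extend it independently to $[s,\infty)$ with the same intensity. By Theorem~\ref{thm:AB}, the resulting forest has the law given by Wilson's algorithm with conditioned walks, and it agrees with $\F_s$ on $\mathcal V$.

If $E(2r)$ holds, follow the futures of $u$ and $v$ until they leave $B_{2r}$. This gives $u',v'\in\partial B_{2r}$ with $u'\nlr_Rv'$. For fixed $u',v'$, this event is determined by two independent conditioned walks. Their joint law has density at most $1/(g(u')g(v'))\le C$ with respect to two simple random walks. So the event has probability at most $C\,\Pi(3r,R)$, and a union bound gives \eqref{eq:doob}.

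Now condition on $\I_{[t,\infty)}$, which is independent of $\I_{[s,t)}$. Put $\ell:=\log(e/\delta)$ and $r_j:=2^{j+2}\delta^{-1}\ell^3$ for $j\ge0$. Let $L_j$ and $L_j'$ be the futures of $0$ and $e_1$ in $\F_t$, stopped just before they first leave $B_{r_j}$. By \eqref{eq:pathcap}, each of them is missed by $\mathcal V$ with probability at most $\exp(-c\delta r_j/\log r_j)$. In particular, there is almost surely a first $j$ for which $\mathcal V$ meets both.

In $\F_s$, the futures of $0$ and $e_1$ follow $L_j$ and $L_j'$ up to their first vertices in $\mathcal V$. Hence $A_s(R)$ implies $E(r_j)$. If $j\ge1$, then in addition $\mathcal V$ misses $L_{j-1}$ or $L'_{j-1}$. By \eqref{eq:doob},
\[
\PP\bigl(A_s(R)\mid\I_{[t,\infty)}\bigr)\le\Pi(r_0,R)+C\sum_{j\ge0}e^{-c\delta r_j/\log r_j}\,r_j^{2d}\,\Pi(3r_j,R).
\]
Corollary~\ref{cor:ball} bounds the first term by $C\delta^{-a}\ell^{45}\pi(R)$. Since $\log r_j\lesssim(j+1)\ell$, it bounds the sum by
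\[
C\pi(R)\sum_{j\ge0}\exp\Bigl(-c\,\frac{2^j\ell^2}{j+1}+C(j+1)\ell\Bigr).
\]
This is $O(\pi(R))$, uniformly in $\ell\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
It suffices to treat a fixed compact interval $J$ with $0<|J|\le1$.

\smallskip\noindent\emph{Lower bound.} Fix $0<\theta<1-a$. For regular $R$, consider the random measure
\[
\nu_R(dt):=\pi(R)^{-1}\mathbf 1_{A_t(R)}\mathbf 1_J(t)\,dt .
\]
Its expected mass is $|J|$. The event $A_t(R)$ is determined by $\I_{[t,\infty)}$, so Proposition~\ref{prop:twotime} gives
\[
\E\bigl[\nu_R(J)^2\bigr]\le\E\iint\frac{\nu_R(ds)\,\nu_R(dt)}{|t-s|^\theta}\le C(\theta).
\]
By the Paley--Zygmund and Markov inequalities, there are $b,c_1>0$ independent of $R$ such that, with probability at least $c_1$, the mass of $\nu_R$ is at least $|J|/2$ and its $\theta$-energy is at most $b$. With probability at least $c_1$, this holds for infinitely many members of a fixed sequence of regular $R\to\infty$.

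A weak subsequential limit $\nu$ of these measures is nonzero and has finite $\theta$-energy. The events $A_t(R)$ decrease in $R$, so $\nu$ is carried by $\bigcap_R\overline{\{t\in J:A_t(R)\}}$. For each $R$, the indicator of $A_t(R)$ changes only at the locally finite set of arrival times of trajectories that visit $B_R$. Any point of the intersection that is not an arrival time therefore belongs to $\mathcal D$. Since $\nu$ has no atoms, it is carried by $\mathcal D\cap J$. The energy method \cite[Chapter 4]{MP10} gives $\dimH(\mathcal D\cap J)\ge\theta$ with positive probability.

The random variable $\dimH(\mathcal D\cap J)$ is invariant under translations of $\Z^d$. The process $\I$ is mixing under these translations, because the $\mu$-mass of trajectories that meet both a finite set and a distant translate of it tends to zero. So the lower bound holds almost surely, and we let $\theta\uparrow1-a$.

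\smallskip\noindent\emph{Upper bound.} Only $d=3$ needs an argument. If $\F_t$ is disconnected, some two neighbours lie in different components. By countable stability and symmetry, it is enough to bound the dimension of $\{t\in J:0\nlr e_1\text{ in }\F_t\}$. Cover $J$ by $O(R)$ intervals of length $1/R$. By Lemma~\ref{lem:first} with witness $B_R$, each of them meets this set with probability at most
\[
\bigl(1+\cp(B_R)/R\bigr)\pi(R)\lesssim R^{-\alpha},
\]
where we used Lemmas~\ref{lem:compare} and \ref{lem:two}. The expected number of intervals needed is $O(R^{1-\alpha})$. By Fatou's lemma, the set has finite $(1-\alpha)$-dimensional Hausdorff measure almost surely.
\end{proof}

\section{Application to dimensions five and higher}\label{sec:high}
Throughout this section $d\ge5$.

\subsection{Upper bounds}
Let $\ell(x,y)$ be the length of the path from $x$ to $y$ in the forest, with $\ell(x,y)=\infty$ if there is none. Run Wilson's algorithm with walks $X$ from $x$ and $Y$ from $y$. If $\ell(x,y)<\infty$, then $X_i=Y_j$ for some $i,j$ with $i+j\ge\ell(x,y)$. Consequently
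\begin{align}
\PP(L\le\ell(x,y)<\infty)&\le\sum_{n\ge L}(n+1)P_x(S_n=y)\lesssim L^{(4-d)/2},\label{eq:length}\\
\E\bigl[(\ell(x,y)+2)\mathbf 1_{\{x\lr y\}}\bigr]&\le\sum_{n\ge0}(n+2)(n+1)P_x(S_n=y).\label{eq:triangle}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
The path from $x$ to $y$ has capacity at most $\ell(x,y)+1$. By Lemma~\ref{lem:first}, the probability that $x\lr y$ at some time in $[0,1]$ is at most \eqref{eq:triangle}. For $d\ge7$ this tends to zero as $|x-y|\to\infty$, by dominated convergence. Given $\varepsilon>0$, choose $x_1,x_2,\dots$ so sparse that these probabilities, summed over all pairs, are less than $\varepsilon$. With probability at least $1-\varepsilon$, the $x_i$ lie in distinct components at every time in $[0,1]$. Let $\varepsilon\to0$ and use stationarity.
\end{proof}

For $d=5,6$ we need to know that a large ball is very unlikely to lie in one tree. Sharper multi-point bounds are proved in \cite{BKPS04}.

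\begin{lemma}\label{lem:onetree}
For each $k\ge1$, we have $\PP(B_r\text{ lies in one component of }\F)\le C(k)\,r^{-k/2}$.
\end{lemma}
\begin{proof}
Let $f(z):=|B_r|^{-1}\sum_{x\in B_r}G(x,z)$, and let $U:=\sum_{n\ge0}f(S_n)$. Since $\sum_zG(x,z)G(z,y)\lesssim(1+|x-y|)^{4-d}$, we have $\sup_yE_yU\lesssim r^{4-d}\le r^{-1}$. By the Markov property, $E_yU^k\le k!\,(C/r)^k$, so $P_y(U>r^{-1/2})\le C(k)r^{-k/2}$.

Run Wilson's algorithm from $k+1$ independent uniform vertices of $B_r$, and let $U_1,U_2,\dots$ be the values of $U$ for the successive infinite walks. Given the first $j$ walks, the next one hits their union with probability at most $U_1+\dots+U_j$. All the starting vertices are thus in one component with probability at most $kC(k)r^{-k/2}+(kr^{-1/2})^k$.
\end{proof}

\begin{prop}\label{prop:upper}
For $d\in\{5,6\}$, almost surely $\dimH\mathcal C\le(6-d)/2$.
\end{prop}
\begin{proof}
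Fix $\varepsilon\in(0,1)$. For $L$ a power of two, let $Z_L$ be the set of $t\in[0,1]$ at which $L\le\ell(0,x)<2L$ in $\F_t$ for some $x\in B_{L^\varepsilon}$. Divide $[0,1]$ into $L$ equal intervals. By Lemma~\ref{lem:first} and \eqref{eq:length}, the expected number of them that meet $Z_L$ is $O(L^{1+d\varepsilon+(4-d)/2})$. Hence $Z:=\limsup_LZ_L$ has dimension at most $(6-d)/2+d\varepsilon$ almost surely.

Suppose that $t\in\mathcal C\cap[0,1]$ and $t\notin Z$. Then there is $L_0$ such that $\ell(0,x)\le2\max(L_0,|x|^{1/\varepsilon})$ in $\F_t$ for all $x$. So for all large $r$, all vertices of $B_r$ are joined within $B_R$, where $R:=3r^{1/\varepsilon}$. By Lemma~\ref{lem:first} with witness $B_R$ and Lemma~\ref{lem:onetree} with $k$ large, the probability that this happens for a given $r$ at some time in $[0,1]$ is at most $C(k)R^{d-2}r^{-k/2}$, which tends to zero. So almost surely there is no such $t$, and $\mathcal C\cap[0,1]\subseteq Z$. Let $\varepsilon\to0$.
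\end{proof}

\subsection{Existence and lower bounds}
For $x\in\Z^d$, let $O_x:=\{t:0\lr x\text{ in }\F_t\}$, so that $\mathcal C=\bigcap_xO_x$. If $t\in O_x$, then $(t-\varepsilon,t]\subseteq O_x$ for some $\varepsilon>0$, because the connecting path is finite. Constants in this subsection may depend on $x$.

\begin{lemma}\label{lem:join}
Almost surely the following holds for every $(W,s)\in\I$. If $W$ meets the futures of both $0$ and $x$ in $\F_{s+}$, then $s\in O_x$.
\end{lemma}
\begin{proof}
In $\F_s$, the two futures are unchanged up to their first vertices $u,v$ on $W$, and all parents on $W$ are given by first entrances of $W$. For $\mu$-almost every $W$, there is a cut time $j$ before the first visits to $u$ and $v$. Consider a vertex first visited at an index $i>j+1$. Its parent is $W_{i-1}$, and by the cut property the first visit to that parent has index in $[j+1,i-1]$. Following parents from $u$ and from $v$ therefore leads to $W_{j+1}$.
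\end{proof}

\begin{lemma}\label{lem:futurecap}
For $M\ge2$,
\[
\PP\bigl(\cp(\Gamma_x[0,n]\cap B_{M\sqrt n})<n/M\bigr)\le C/M+\varepsilon_n,
\]
where $\varepsilon_n\to0$ does not depend on $M$.
\end{lemma}
\begin{proof}
Realize $\Gamma_x$ as the loop erasure of the forward half of a two-sided walk $S$ from $x$. The set $A:=\{S_j:0\le j\le n\text{ is a cut time}\}$ is contained in $\Gamma_x[0,n]$, and $|A|\ge\kappa n/2$ with probability tending to one. The sum $\sum_{0\le i,j\le n}G(S_i,S_j)$ has mean $O(n)$. So except with probability $O(1/M)$, this sum is at most $\kappa^2Mn/4$ and $S[0,n]\subseteq B_{M\sqrt n}$. Now apply \eqref{eq:cap}.
\end{proof}

\begin{prop}\label{prop:dense}
For $d\in\{5,6\}$ and each $x$, the interior of $O_x$ is almost surely dense.
\end{prop}
\begin{proof}
We first show that almost surely
\begin{equation}\label{eq:infinite}
\mu(W\text{ meets both }\Gamma_0\text{ and }\Gamma_x)=\infty .
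\end{equation}
Fix $M$. By Lemma~\ref{lem:futurecap} and Fatou's lemma, with probability at least $1-C/M$ there are infinitely many $n$ for which both $\Gamma_0[0,n]\cap B_{M\sqrt n}$ and $\Gamma_x[0,n]\cap B_{M\sqrt n}$ have capacity at least $n/M$. On this event, \eqref{eq:both} gives for every $k$
\[
\mu(W\text{ meets both }\Gamma_0[k,\infty)\text{ and }\Gamma_x)\ge\limsup_{n\to\infty}\,c\Bigl(\frac nM-k\Bigr)\frac nM(M\sqrt n)^{2-d}\ge c(M)>0,
\]
because $d\le6$. If the measure in \eqref{eq:infinite} were finite, the trajectories that meet $\Gamma_0$ in infinitely many vertices would thus have positive measure. This is almost surely false, since for every $z$,
\[
\E\int\mathbf 1_{\{z\in W\}}|W\cap\Gamma_0|\,\mu(dW)\le2\sum_uG(z,u)G(0,u)<\infty .
\]
Letting $M\to\infty$ proves \eqref{eq:infinite}.

Let $H_n(\F)$ be the set of trajectories that meet both $\Gamma_0[0,n]$ and $\Gamma_x[0,n]$. For a bounded interval $J$ of positive length, \eqref{eq:infinite} and Fubini's theorem give $\int_J\mu(H_n(\F_s))\,ds\uparrow\infty$ almost surely. By Lemma~\ref{lem:clock}, there are almost surely $n$ and $(W,s)\in\I_J$ with $W\in H_n(\F_{s+})$. Lemma~\ref{lem:join} gives $s\in O_x$. Apply this to all rational intervals.
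\end{proof}

In dimension five we need to know how long the connections last.

\begin{lemma}\label{lem:lasting}
Let $d=5$, $x\in\Z^5$ and $\varepsilon\in(0,1/2)$. As $n\to\infty$, a given interval $J$ of length $n^{-1/2+\varepsilon}$ contains a closed subinterval of $O_x$ of length $n^{-1-2\varepsilon}$ with probability tending to one.
\end{lemma}
\begin{proof}
Put $m:=\lceil n^{1+\varepsilon}\rceil$ and $K:=\Gamma_0[0,n]\cup\Gamma_x[0,n]$. Index the trajectories that visit $K$ from their first visit to $K$. Let $H(\F)$ consist of those in $H_n(\F)$ that have a cut time in $[-m,-1]$ and do not visit $K$ after index $m$. By \eqref{eq:mu} and Lemma~\ref{lem:cut},
\[
\mu\bigl(H_n(\F)\setminus H(\F)\bigr)\lesssim|K|\bigl(m^{-1/2}\log^2m+|K|m^{-3/2}\bigr)\lesssim n^{(1-\varepsilon)/2}\log^2n .
\]
Lemma~\ref{lem:futurecap} with $M=\log n$ and \eqref{eq:both} give $\mu(H_n(\F))\gtrsim n^{1/2}/\log^5n$ with probability tending to one. Hence $\mu(H(\F))\ge n^{1/2-\varepsilon/4}$ with probability tending to one.

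Let $J^+$ be the right half of $J$. By Markov's inequality, with probability tending to one the last bound holds for $\F_s$ at half or more of the times $s\in J^+$. So $\int_{J^+}\mu(H(\F_s))\,ds\to\infty$ in probability. By Lemma~\ref{lem:clock}, with probability tending to one there is $(W,s)\in\I_{J^+}$ with $W\in H(\F_{s+})$. Take the largest such $s$, which is a stopping time when time runs backwards.

The proof of Lemma~\ref{lem:join} shows that the path from $0$ to $x$ in $\F_s$ lies in $K\cup W[-m,m]$, so it has $O(m)$ vertices. By the strong Markov property, no trajectory visits it during $[s-n^{-1-2\varepsilon},s)$ with conditional probability at least $\exp(-Cmn^{-1-2\varepsilon})$, which tends to one. On that event $[s-n^{-1-2\varepsilon},s]\subseteq J\cap O_x$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mid}]
By Proposition~\ref{prop:dense} and Baire's theorem, $\mathcal C=\bigcap_xO_x$ contains a dense $G_\delta$ set. Proposition~\ref{prop:upper} gives the upper bound on the dimension, which completes the case $d=6$.

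Let $d=5$, and fix a compact interval $J$ with $0<|J|\le1$. Fix $\varepsilon\in(0,1/2)$ and put $\theta:=(1/2-\varepsilon)/(1+2\varepsilon)$. Enumerate $\Z^5$ as $x_1,x_2,\dots$. Call a cell $[i\delta,(i+1)\delta]\subseteq J$ \emph{$k$-good} if it contains a closed subinterval of $O_{x_k}$ of length $\delta^{1/\theta}$. By Lemma~\ref{lem:lasting}, the proportion of $k$-good cells tends to one in probability along $\delta=n^{-1/2+\varepsilon}$. So almost surely, for each $k$, it tends to one along a subsequence.

Fix $0<\theta'<\theta$. We build a nested family of intervals carrying a measure. Generation $0$ is $J$, of length $l_0:=|J|$ and mass $m_0:=l_0^{\theta'}$. Suppose that generation $k-1$ consists of finitely many intervals of length $l_{k-1}$ with disjoint interiors, each of mass at most $m_{k-1}$. Choose $\delta_k$ so small that each of them contains at least $l_{k-1}/(2\delta_k)$ cells of length $\delta_k$ that are $k$-good. In each such cell select a closed subinterval of $O_{x_k}$ of length $l_k:=\delta_k^{1/\theta}$, and share the mass equally among them. Each receives at most
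\[
m_k:=2m_{k-1}\delta_k/l_{k-1}.
\]
Since $\delta_k=l_k^\theta$, we may take $\delta_k$ so small that also $m_k\le l_k^{\theta'}$.

The limiting measure is carried by $\mathcal C\cap J$. An interval of length $u\in[l_k,l_{k-1})$ meets at most $u/\delta_k+3$ cells of length $\delta_k$. Its mass is therefore at most
\[
(u/\delta_k+3)\,m_k\le2u\,l_{k-1}^{\theta'-1}+3l_k^{\theta'}\le5u^{\theta'} .
\]
The mass distribution principle \cite[Chapter 4]{MP10} gives $\dimH(\mathcal C\cap J)\ge\theta'$. Let $\theta'\uparrow\theta$ and $\varepsilon\downarrow0$, and take all rational intervals $J$.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:low} does not determine how many components $\F_t$ can have at an exceptional time. The method would require estimates for three or more disjoint futures in place of Lemmas~\ref{lem:compare} and \ref{lem:two}. We have not proved such estimates, and this finer question is left open.
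\end{rmk}

\end{document}
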